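\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem*{informaltheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\1}{\mathbf 1}
\newcommand{\ms}{\mathsf s}
\newcommand{\mm}{\mathsf m}
\newcommand{\my}{\mathsf y}
\newcommand{\mo}{\mathsf o}
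\newcommand{\me}{\mathsf e}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\ER}{Erd\H{o}s--R\'enyi }

\title{Entropy, Optimal Testing and Optimal Recovery for\\
Random Geometric Graphs in Proportional Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much information a dense random geometric graph carries when the dimension $d$ is proportional to the number of vertices $n$. The latent points $X_1,\dots,X_n$ are independent and uniform on $\mathbb S^{d-1}$, and edges are conditionally independent with probabilities $K_d(\langle X_i,X_j\rangle)$. Earlier work locates the dimension at which geometry becomes detectable, where signed cycle counts are often optimal. At the scale $d\asymp n$, where the inner products of the hard threshold graph become recoverable, only orders of magnitude were known.

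We compute the exact limits of the Kullback--Leibler divergence from the \ER graph, of the entropy of the graph, and of the Bayes risk for the latent inner products. All three are given by one scalar variational problem. The result holds for the hard threshold graph at every fixed density and every ratio $d/n$, for a class of soft kernels at every ratio, and for every measurable kernel profile once $d/n$ exceeds an absolute constant. A polynomial-time iteration of entrywise and spectral steps attains both the optimal error exponent for testing and the Bayes risk.
\end{abstract}

{\small\noindent\textbf{\textit{Keywords---}} Random geometric graph; hypothesis testing; entropy; matrix denoising; free probability}

\tableofcontents

\section{Introduction}

\subsection{Model and testing problem}

The links of a network often reflect attributes of its vertices that are never recorded. Latent position models~\cite{HRH02} describe this by giving each vertex a hidden vector and drawing the edges independently given these vectors. In the spherical \emph{random geometric graph} (RGG), the vectors $X_1,\dots,X_n$ are independent and uniform on $\mathbb S^{d-1}$. The pair $\{i,j\}$ is then an edge with probability $K_d(\langle X_i,X_j\rangle)$, for a measurable kernel $K_d:[-1,1]\to[0,1]$. Write $A$ for the adjacency matrix and $P$ for its law. Let $Q$ be the law of the \ER graph with the same edge density $p_d$.

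Most work on this model asks when $P$ can be distinguished from $Q$. For the dense hard threshold kernel, the critical dimension is $d\asymp n^3$~\cite{BDER16}. For a fixed smooth kernel with $K'(0)\neq0$ it is $n^{3/4}$~\cite{MWX26}. Huang and Li~\cite{HL26} connected these two cases. They showed that signed triangles and quadrilaterals attain the threshold for large families of kernels, and asked how the kernel determines the optimal statistic in general.

These results locate the point at which the information in the graph vanishes. They do not say how much information is present once the geometry is visible, or which statistic extracts it. The central scale for this question is
\begin{equation}\label{eq:regime}
 n,d\to\infty,\qquad n/d\to\beta\in(0,\infty),
\end{equation}
which we assume throughout. Here the latent points have as many degrees of freedom, up to a constant, as the graph has pairs of vertices. The expansions in subgraph counts that work near the detection threshold then have no small parameter.

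Let $N=\binom n2$. Define $S_{ij}=\sqrt d\langle X_i,X_j\rangle$ for $i\ne j$, and $S_{ii}=0$. We seek the limits of
\[
 \frac{\KL(P\Vert Q)}N,\qquad \frac{\Ent(A)}N,\qquad
 \mmse_n=\E\big[(S_{12}-\E[S_{12}\mid A])^2\big],
\]
where $\Ent$ is Shannon entropy. The first quantity governs the error of the best test. The second counts the typical geometric graphs, and the third is the error of the best estimator. Each depends on the posterior law of a matrix whose rank is proportional to its size, observed through a nonlinear channel.

\begin{informaltheorem}[Informal]
For the hard threshold kernel, and for the other kernels described below, these three limits exist and are given by an explicit scalar formula. The optimal test and the optimal estimator can be approximated in polynomial time.
\end{informaltheorem}

\subsection{Main results}

Inner products are of order $d^{-1/2}$, so we describe the kernel on that scale. We assume that it has a \emph{profile} $k:\R\to[0,1]$, meaning that
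\[
 k_d(s):=K_d(s/\sqrt d)\longrightarrow k(s)\quad\text{for almost every }s .
\]
Let $\ms\sim N(0,1)$, and assume that $p=\E[k(\ms)]$ lies in $(0,1)$. The hard RGG of density $p$ has profile $\1\{s\ge\tau_p\}$, where $\Prob[\ms\ge\tau_p]=p$. A fixed kernel with distinct one-sided limits at zero has a step profile.

The formula has two ingredients. The first depends only on the kernel. Given $\ms$, draw $\my\sim\mathrm{Bern}(k(\ms))$. For $b\ge1$, let $\mm_b$ be a \emph{Gaussian prediction of precision $b$}. By this we mean that $\mm_b$ and $\ms-\mm_b$ are independent centered Gaussian variables, that $\Var(\ms-\mm_b)=1/b$, and that $\mm_b$ is independent of $\my$ given $\ms$. Define
\[
 \cI(b)=I(\my;\mm_b),\qquad
 v(b)=\E[\Var(\ms\mid\mm_b,\my)],\qquad
 J(b)=1-b\,v(b).
\]
Thus $J(b)$ is the fraction of the remaining variance that one edge explains.

The second ingredient depends only on $\beta$. Let $\mu_\beta$ be the Marchenko--Pastur law with mean zero, variance one and $R$-transform $g/(1-\sqrt\beta g)$. For $a\ge0$, dilate $\mu_\beta$ by $\sqrt a$ and take its free convolution with the standard semicircle law. The result has a density $\rho_a$, whose Cauchy transform $g(z)$ solves the cubic equation $z=1/g+g+ag/(1-\sqrt{a\beta}\,g)$. Define
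\[
 \varphi(a)=\frac{4\pi^2}3\int\rho_a^3,\qquad
 \Sigma(a)=\iint\log|x-y|\,\rho_a(x)\rho_a(y)\,dx\,dy,
\]
\[
 b(a)=\frac{a\varphi(a)}{1-\varphi(a)},\qquad
 \delta(a)=\Sigma(a)+\frac14+\frac12\log\varphi(a),
\]
with $b(0)=1$.

\begin{definition}[Regular pairs]\label{def:regular}
The pair $(k,\beta)$ is \emph{regular} if, for all $t\in[0,1]$ and $\lambda\ge0$, the equation
\begin{equation}\label{eq:fixed}
 \varphi(a)=\frac{b(a)}{b(a)+\lambda}\big(1-tJ(b(a)+\lambda)\big)
\end{equation}
has exactly one solution $a\ge0$.
\end{definition}

A solution always exists (Section~\ref{sec:scalar}). We write $a_{t,\lambda}$ for the smallest one, and $b_{t,\lambda}=b(a_{t,\lambda})$. Let $h$ be the binary entropy function.

\begin{theorem}[Information limits]\label{thm:main}
Let $(k,\beta)$ be regular, and define
\begin{equation}\label{eq:K}
 \cK=\max_{a\ge0}\big\{\cI(b(a))-\delta(a)\big\}.
\end{equation}
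Then $\cK=\int_0^1\cI(b_{t,0})\,dt$, and
\[
 \frac{\KL(P\Vert Q)}N\to\cK,\qquad
 \frac{\Ent(A)}N\to h(p)-\cK,\qquad
 \mmse_n\to v(b_{1,0}).
\]
\end{theorem}

The next theorem shows that the hypothesis covers the standard models.

\begin{theorem}[Regular kernels]\label{thm:regular}
The pair $(k,\beta)$ is regular in each of the following cases.
\begin{itemize}
\item[(a)] The function $J$ is nonincreasing, and $\beta>0$ is arbitrary. This holds if $k$ and $1-k$ are log-concave. It also holds if $k$ is constant on each of $(-\infty,0)$ and $(0,\infty)$.
\item[(b)] The profile $k$ is arbitrary and $\beta\le\beta_0$, where $\beta_0>0$ is an absolute constant.
\end{itemize}
\end{theorem}

Part (a) includes the hard RGG at every density $p\in(0,1)$, the probit and logistic profiles, and every fixed kernel with distinct one-sided limits at zero. Part (b) requires neither monotonicity nor continuity. We next show that the limits can be attained efficiently.

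\begin{theorem}[Optimal tests and estimators]\label{thm:algorithm}
Let $(k,\beta)$ be regular and fix $\eps\in(0,1)$.
\begin{itemize}
\item[(a)] Every test with power at least $1-\eps$ under $P$ has type I error at least $\exp(-N(\cK+o(1)))$ under $Q$.
\item[(b)] For all large $n$, there is a randomized test with power at least $1-\eps$ and type I error at most $\exp(-N(\cK-\eps))$. There is also an estimator with $\E[(\widehat S_{12}-S_{12})^2]\le v(b_{1,0})+\eps$.
\end{itemize}
Both procedures in \textup{(b)} use a number of eigendecompositions and entrywise maps that does not depend on $n$.
\end{theorem}

The formula simplifies at the two ends of the proportional regime. Let $\phi$ and $\mathsf N$ be the standard normal density and distribution function.

\begin{corollary}[Limiting cases]\label{cor:limits}
\leavevmode
\begin{itemize}
\item[(a)] For every profile, $\cK=\beta\gamma^6/6+o(\beta)$ as $\beta\to0$, where $\gamma=\E[\ms k(\ms)]/\sqrt{p(1-p)}$.
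\item[(b)] For the hard RGG, $v(b_{1,0})\sim4/(c_p\beta)^2$ as $\beta\to\infty$, where
$c_p=\phi(\tau_p)\int\phi^2/(\mathsf N(1-\mathsf N))$.
\end{itemize}
\end{corollary}

In (a), the leading term of $N\cK$ is $\frac12\binom n3\gamma^6/d$. This is half the squared signal-to-noise ratio of the signed triangle count. Thus~\eqref{eq:K} extends the triangle calculation to the regime $d\asymp n$. In (b), the optimal squared error is of order $(d/n)^2$, and by Theorem~\ref{thm:algorithm} this rate and its constant are reached in polynomial time.

\subsection{Proof overview}

We do not analyze the posterior directly. Instead, we analyze one algorithm exactly, and show that any better predictor would contradict the chain rule for mutual information. We work in a larger model in which each pair of the graph is revealed with probability $t$, and $S$ is also observed in Gaussian noise at signal-to-noise ratio $\lambda$.

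\medskip\noindent\textbf{The algorithm.}
It alternates between two kinds of matrices.
\begin{itemize}
\item \textbf{Entrywise step.} Suppose that the entries of $M$ are Gaussian predictions of those of $S$, independent of the noise on the same pair. We combine each entry with its observation and subtract the linear part in $M$. The output is $S+W$, where $W$ behaves as a semicircular matrix free from $S$.
\item \textbf{Spectral step.} We apply a function to the eigenvalues of $S+W$, chosen so that the output is uncorrelated with $W$. The entries of the output are again Gaussian predictions, independent of the noise on the same pair.
\end{itemize}
The main difficulty is to justify these descriptions at every round. No fresh randomness enters, and $W$ is a nonlinear function of $S$ and of all earlier iterates. We expand each iterate in polynomials indexed by graphs with two roots. Entrywise products then act as parallel composition and obey the classical Wick rule. Matrix products act as series composition and obey the free Wick rule. The fixed points of the resulting recursion are the solutions of~\eqref{eq:fixed}.

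\medskip\noindent\textbf{Matching bounds.}
Revealing the graph in layers, and predicting each layer from the earlier ones, gives an upper bound on $I(S;A)$. For a lower bound, we add Gaussian observations to the whole graph. When $\lambda$ is large, the graph contributes little, and the information can be computed from eigenvalues alone. The algorithm limits how quickly the information can fall as $\lambda$ decreases to zero. For a regular pair the two bounds agree.

\medskip\noindent\textbf{Regularity.}
The key fact is that $\varphi$ is strictly decreasing. We derive this from the subordination equation for free convolution.

\subsection{Related work}

For the hard kernel, the detection threshold was found in the dense case in~\cite{BDER16}. It was recently extended to wide ranges of sparse densities~\cite{HMS26,DMSWX26a,DMSWX26b}. General kernels were studied in~\cite{MWX26,Luo26,HL26}, and optimal tests at the critical dimension in~\cite{MW26}. For $n\le d/2$, Huang and Li~\cite{HL26} prove the bound $\KL(P\Vert Q)\le\binom n3/(2d)+O(n^4/d^2)$ for every kernel. Recovery of the inner products is studied in~\cite{EMP22,LS23,MZ24}, and the number of geometric graphs in~\cite{BB25}. These works give thresholds and orders of magnitude, but not the limits in Theorem~\ref{thm:main}.

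Our problem is an instance of matrix factorization at extensive rank. For additive Gaussian noise, the model is rotation invariant. The optimal spectral estimator goes back to~\cite{BABP16}, and formulas for the mutual information appear in~\cite{MKMZ22,BM22,PBM24}. For general entrywise channels, a replica formula was proposed in~\cite{KKMSZ16}, and~\cite{MKMZ22} argued that it is only an approximation. The closest earlier results concern measurements of a matrix along independent random directions~\cite{MTMKZ24,XMZK25}. Those papers also combine message passing with spectral denoising. A graph has no such random directions, since each entry is observed once in a fixed basis. We are not aware of an earlier proof of the limiting mutual information for a nonlinear entrywise channel at extensive rank.

Several of our tools have precedents. The iteration is modeled on orthogonal and vector approximate message passing~\cite{MP17,RSF19}. The spectrum produced by its first entrywise step is that of a kernel random matrix~\cite{CS13}. Our graph expansions are in the spirit of~\cite{AMP16,JP25}. Proving optimality by integrating the error of an algorithm is the area argument of coding theory~\cite{MMU08}, which was applied to block models in~\cite{DAM17}.

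\subsection{Notation and paper organization}

Logarithms are natural. For a random $n\times n$ matrix $B$, write $\|B\|=n^{-1}(\E\|B\|_F^2)^{1/2}$. All matrices produced by our algorithm are symmetric, have zero diagonal, and have a law invariant under relabeling the vertices. For such a matrix, $\|B\|^2=(1-1/n)\E[B_{12}^2]$. Constants may depend on fixed graphs, functions and moment orders, but not on $n$ or $d$.

\medskip\noindent\textbf{Paper organization.}
Section~\ref{sec:algorithm} constructs the algorithm from two propositions, which are proved in Section~\ref{sec:networks}. Section~\ref{sec:area} proves Theorems~\ref{thm:main} and~\ref{thm:algorithm}. Section~\ref{sec:regular} proves Theorem~\ref{thm:regular} and Corollary~\ref{cor:limits}. Section~\ref{sec:discussion} discusses what remains open. The appendices contain the estimates on free convolution and on the Gaussian model.

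\section{Prediction by entrywise and spectral steps}\label{sec:algorithm}

Nothing in this section requires regularity, except where stated.

\subsection{Scalar estimates}\label{sec:scalar}

Let $\iota(b)=I(\ms;\my\mid\mm_b)=\iota(1)-\cI(b)$.

\begin{lemma}[The edge channel]\label{lem:scalar}
The functions $v$ and $\iota$ are continuously differentiable and nonincreasing on $[1,\infty)$, and $\iota(b)\to0$ as $b\to\infty$. Moreover,
\[
 \iota'(b)=-\frac{J(b)}{2b},\qquad
 v'(b)=-\E\big[\Var(\ms\mid\mm_b,\my)^2\big]\ge-\frac3{b^2},\qquad
 0\le J(b)\le1-e^{-2\iota(b)}\le\frac34 .
\]
\end{lemma}

\begin{proof}
Observing $\mm_b$ is equivalent to observing $\ms$ in Gaussian noise at signal-to-noise ratio $b-1$. In this channel, the derivative of the mutual information is half the mean posterior variance~\cite{GSV05}. The derivative of the mean posterior variance is minus its mean square~\cite{GWSV11}. Apply these formulas conditionally on $\my$, and use $I(\ms;\mm_b,\my)=\frac12\log b+\iota(b)$. This gives both derivatives. Jensen's inequality bounds $-v'(b)$ by $\E[(\ms-\mm_b)^4]=3/b^2$.

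The Gaussian rate--distortion bound, applied given $\mm_b$, shows that $v(b)\ge e^{-2\iota(b)}/b$. Also $\iota\le\log2$. Finally, $\E[k(\ms)\mid\mm_b]\to k(\ms)$ in $L^2$, so $\iota(b)\to0$.
\end{proof}

For $\Delta>0$, let $\varrho_\Delta$ be the density of the free convolution of $\mu_\beta$ with the semicircle law of variance $\Delta$. It is continuous and compactly supported~\cite{Bia97}. Define
\[
 \xi_\Delta(x)=2\,\mathrm{p.v.}\!\int\frac{\varrho_\Delta(y)}{x-y}\,dy,\qquad
 \Phi_\Delta=\int\xi_\Delta^2\varrho_\Delta=\frac{4\pi^2}3\int\varrho_\Delta^3 .
\]
These are the conjugate variable and the free Fisher information~\cite[Chapter~8]{MS17}. For H\"older continuous $f$, symmetrizing the principal value gives
\begin{equation}\label{eq:conjugate}
 \int f\xi_\Delta\varrho_\Delta
 =\iint\frac{f(x)-f(y)}{x-y}\,\varrho_\Delta(x)\varrho_\Delta(y)\,dx\,dy .
\end{equation}
Rescaling gives, for $a=1/\Delta$,
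\begin{equation}\label{eq:rescale}
 \varphi(a)=\Delta\Phi_\Delta=\frac{b(a)}{a+b(a)},\qquad
 \frac1{b(a)}=\frac1{\Phi_\Delta}-\Delta .
\end{equation}

\begin{lemma}[The spectral functions]\label{lem:free}
The following statements hold on $[0,\infty)$.
\begin{itemize}
\item[(a)] $\varphi$ is continuous and strictly decreasing, with $\varphi(0)=1$.
\item[(b)] $b$ is continuous and nondecreasing.
\item[(c)] $\Sigma(0)=-1/4$ and $\Sigma'(a)=1/(2(a+b(a)))$.
\item[(d)] There are an absolute constant $\kappa_0>0$ and a fixed smooth function $\Xi$ on $[0,1]\times[0,\kappa_0]$, with $\Xi(\theta,0)=\theta$, such that
\[
 1-1/b(a)=\beta\theta\,\Xi\big(\theta,\sqrt{\beta\theta}\big),\qquad\theta=\frac a{1+a},
\]
whenever $\beta\theta\le\kappa_0^2$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:free}. Define
\[
 v_{t,\lambda}(b)=\frac{1-tJ(b+\lambda)}{b+\lambda},\qquad
 D_{t,\lambda}(a)=b(a)\,v_{t,\lambda}(b(a))-\varphi(a).
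\]
Equation~\eqref{eq:fixed} reads $D_{t,\lambda}(a)=0$. Clearly $D_{t,\lambda}(0)\le0$.

We claim that $D_{t,\lambda}(a)>0$ for all large $a$, uniformly over $t\in[0,1]$ and $\lambda\le\Lambda$. By Lemma~\ref{lem:scalar}, $b\,v_{t,\lambda}(b)$ is at least $1/(4+4\Lambda)$. It also exceeds $\varphi(1)$ for all $b$ above some $b_0$. If $a\ge1$ and $b(a)\ge b_0$, the claim follows from Lemma~\ref{lem:free}(a). If $b(a)<b_0$, it follows from $\varphi(a)\le b_0/a$.

Hence $a_{t,\lambda}$ exists, and $D_{t,\lambda}<0$ on $[0,a_{t,\lambda})$. For a regular pair, $D_{t,\lambda}>0$ on $(a_{t,\lambda},\infty)$, and compactness shows that $a_{t,\lambda}$ is continuous in $(t,\lambda)$.

\subsection{Two classes of matrices}

Let $G$ be an $n\times d$ matrix of independent standard Gaussian variables, and let $X_i$ be its normalized $i$th row. To each unordered pair attach independent noise $E_{ij}=(U_{ij},U'_{ij},Z_{ij})$. Here $U_{ij},U'_{ij}$ are uniform on $[0,1]$, $Z_{ij}$ is standard normal, and the three are independent. Set $A_{ij}=\1\{U_{ij}\le k_d(S_{ij})\}$. In the model with parameters $(t,\lambda)$ we observe
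\[
 O_{ij}=\big(\1\{U'_{ij}<t\},\ \1\{U'_{ij}<t\}A_{ij},\ \sqrt\lambda S_{ij}+Z_{ij}\big).
\]
Let $\me$ be a copy of $E_{12}$ independent of $\ms$. Define $\my$ and $\mo$ from $(\ms,\me)$ in the same way, with $k$ in place of $k_d$. Then $\E[\Var(\ms\mid\mm_b,\mo)]=v_{t,\lambda}(b)$.

\begin{definition}[Networks]
A \emph{network} $F$ is a finite simple graph with an ordered pair of distinct roots, in which every vertex lies on a simple path between the roots. Each vertex is a \emph{sample} vertex or a \emph{coordinate} vertex, and the roots are sample vertices. No edge joins two coordinate vertices. Each edge $e$ between sample vertices carries a bounded function $f_e$ with $\E[f_e(\me)]=0$.

The network has a \emph{single branch} if its roots are not adjacent and its other vertices induce a connected graph. It is \emph{inseparable} if no non-root vertex separates the roots.
\end{definition}

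A \emph{placement} of $F$ maps its sample vertices injectively into $[n]$ and its coordinate vertices injectively into $[d]$. An edge placed on sample $i$ and coordinate $c$ has value $G_{ic}$. An edge $e$ placed on samples $i,j$ has value $f_e(E_{ij})$. Suppose that $F$ has $v_1$ non-root sample vertices and $v_2$ coordinate vertices. Define $T_F(i,i)=0$ and
\[
 T_F(i,j)=n^{-v_1/2}d^{-v_2/2}
 \sum_{\substack{\text{placements with}\\\text{roots at }i,j}}\ \prod_{e\in F}(\text{value of }e),\qquad i\ne j .
\]
Let $s$ be the path of length two through a coordinate vertex. Then $\widetilde S:=T_s$ is the off-diagonal part of $GG^\top/\sqrt d$, and $\|S-\widetilde S\|\to0$.

\begin{definition}[Types]
A sequence of symmetric matrices $M$ is of \emph{Gaussian type} if, for every $\eps>0$, there is a fixed finite combination $\widetilde M=\sum_Fc_FT_F$ of single-branch networks with $\limsup\|M-\widetilde M\|\le\eps$. It is of \emph{noise type} if the same holds with inseparable networks.
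\end{definition}

Exchanging the roots preserves both classes of networks, so we may take $\widetilde M$ symmetric. The matrices $0$ and $S$ are of Gaussian type. The following two propositions pass from each type to the other.

\begin{proposition}[Entrywise step]\label{prop:entry}
Let $M$ be of Gaussian type. Then $(S_{12},M_{12},E_{12},A_{12})$ converges in law to $(\ms,\mm,\me,\my)$, where $(\ms,\mm)$ is centered Gaussian and independent of $\me$.

Let $f$ be bounded and Lipschitz, and suppose that $\mathsf w=f(\mm,\mo)+c_0+c_1\ms+c_2\mm$ is orthogonal to $1$, $\ms$ and $\mm$. Then the matrix with off-diagonal entries
\[
 W_{ij}=f(M_{ij},O_{ij})+c_0+c_1S_{ij}+c_2M_{ij}
\]
is of noise type, and $\E[W_{12}^2]\to\E[\mathsf w^2]$.
\end{proposition}

\begin{proposition}[Spectral step]\label{prop:spectral}
Let $W$ be of noise type, with $\E[W_{12}^2]\to\Delta>0$. Let $\eta$ be Lipschitz, with $\int\eta\,\xi_\Delta\varrho_\Delta=0$. Let $M$ be the off-diagonal part of $\sqrt n\,\eta((S+W)/\sqrt n)$, where $\eta$ acts on eigenvalues. Then $M$ is of Gaussian type, and its limit $\mm$ satisfies
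\[
 \E[\ms\mm]=\int x\,\eta(x)\varrho_\Delta(x)\,dx,\qquad
 \E[\mm^2]=\Var_{\varrho_\Delta}(\eta).
\]
\end{proposition}

\subsection{The iteration}

Call $b$ \emph{attainable} if a fixed finite sequence of entrywise and spectral maps of $O$ produces a matrix of Gaussian type with limit $(\ms,\mm_b)$. The zero matrix attains $b=1$.

\begin{proposition}[Attainable precision]\label{prop:iteration}
For all $t$ and $\lambda$, the supremum of the attainable values is at least $b_{t,\lambda}$.
\end{proposition}

\begin{proof}
Let $M$ attain $b$. Put $j=1-b\,v_{t,\lambda}(b)$ and $\alpha(b)=1/v_{t,\lambda}(b)-b$, and suppose that $\alpha(b)>0$. Consider
\[
 \mathsf r=\mm_b+\big(\E[\ms\mid\mm_b,\mo]-\mm_b\big)/j .
\]
The variable $\E[\ms\mid\mm_b,\mo]-\mm_b$ is centered and orthogonal to $\mm_b$. Its variance and its covariance with $\ms$ both equal $j/b$. Hence $\mathsf r-\ms$ is orthogonal to $1,\ms,\mm_b$, and has variance $(1-j)/(bj)=1/\alpha(b)$.

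Choose a bounded Lipschitz $f$ with $f(\mm_b,\mo)$ close to $\mathsf r$ in $L^2$. Write its projection onto $1,\ms,\mm_b$ as $c_0+c_1\ms+c_2\mm_b$, so that $c_1$ is close to one. Form the matrix
\[
 R_{ij}=\big(f(M_{ij},O_{ij})-c_0-c_2M_{ij}\big)/c_1,\qquad i\ne j .
\]
By Proposition~\ref{prop:entry}, $R-S$ is of noise type. Its limiting variance $\Delta$ is as close to $1/\alpha(b)$ as we wish.

Next let $\eta_*(x)=x-\xi_\Delta(x)/\Phi_\Delta$. By~\eqref{eq:conjugate}, $\int\xi_\Delta\varrho_\Delta=0$ and $\int x\xi_\Delta\varrho_\Delta=1$. Thus $\eta_*$ is centered and orthogonal to $\xi_\Delta$, and by~\eqref{eq:rescale},
\[
 \int x\eta_*\varrho_\Delta=\int\eta_*^2\varrho_\Delta
 =1+\Delta-\frac1{\Phi_\Delta}=1-\frac1{b(1/\Delta)} .
\]
Approximate $\eta_*$ in $L^2(\varrho_\Delta)$ by a Lipschitz function, and add a small multiple of $x$ to restore orthogonality to $\xi_\Delta$. Apply Proposition~\ref{prop:spectral} to $R$ and rescale the output. We conclude that values arbitrarily close to $b(\alpha(b))$ are attainable.

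Suppose that the supremum $b^*$ is smaller than $b_{t,\lambda}$. Let $a^*$ be the largest $a$ with $b(a)=b^*$. Then $a^*<a_{t,\lambda}$, so $D_{t,\lambda}(a^*)<0$. By~\eqref{eq:rescale}, this says that $\alpha(b^*)>a^*$. Hence $b(\alpha(b^*))>b^*$. By continuity, one more round from an attainable value near $b^*$ exceeds $b^*$, which is a contradiction.
\end{proof}

A final entrywise map approximates $\E[\ms\mid\mm_b,\mo]$ by a bounded Lipschitz function. Since $v_{t,\lambda}$ is continuous and nonincreasing, for every $\eps>0$ we obtain an estimator with
\begin{equation}\label{eq:estimator}
 \limsup\E[(\widehat S_{12}-S_{12})^2]\le v_{t,\lambda}(b_{t,\lambda})+\eps .
\end{equation}

\section{Network expansions}\label{sec:networks}

This section proves Propositions~\ref{prop:entry} and~\ref{prop:spectral}. We begin with two moment bounds.

\begin{lemma}[Moment bounds]\label{lem:moments}
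\leavevmode
\begin{itemize}
\item[(a)] Consider a fixed simple graph with some vertices held at fixed indices and $u$ vertices summed injectively, none of the latter isolated. Suppose that each edge carries a centered function of its own variable $G_{ic}$ or $E_{ij}$, with all moments finite. Then the sum is $O(n^{u/2})$ in every $L^q$.
\item[(b)] For every network $F$ and integer $q\ge1$, we have $\E\|T_F/\sqrt n\|_{\mathrm{op}}^{2q}=O(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), expand the $2q$th moment. In a nonzero term every edge variable appears at least twice, and therefore so does every summed index. There are $O(n^{qu})$ such terms.

For (b) we use the coloring argument of~\cite{AMP16}. Color each sample index and each coordinate index independently by a uniformly chosen vertex of $F$ of the same kind. Let $T$ be the part of $T_F$ in which every vertex is placed on an index of its own color. Then $T_F$ is a constant times the average of $T$ over colorings, so it suffices to bound $\E\Tr(TT^\top/n)^q$ for a fixed coloring.

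This trace is a sum over $2q$ placements of $F$, glued cyclically at their roots. In a nonzero term each edge variable is repeated, and it can only be repeated by a copy of the same edge of $F$. Let $F$ have $v$ non-root vertices, and fix a simple path of length $\ell$ between its roots. The copies of this path form a closed walk with at most $q\ell$ distinct edges, and hence at most $q\ell+1$ distinct vertices. Each of the other $v-\ell+1$ vertices of $F$ has at most $q$ distinct images. The total is at most $q(v+1)+1$ indices, while the normalization is of order $n^{-q(v+1)}$.
\end{proof}

In the next two proofs we expand a product of network sums in the same way. We first fix which vertices of the different networks share an index. On each edge that is covered more than once, we write the product of the values as its mean plus a centered function, and we expand. In each resulting term, call a summed index \emph{free} if all of its edges have been replaced by means. A free index contributes a factor of order $n$. By Lemma~\ref{lem:moments}(a), every other summed index contributes $\sqrt n$.

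\subsection{Entrywise products}

The \emph{parallel composition} of networks identifies their roots and keeps their other vertices disjoint.

\begin{lemma}[Classical Wick rule]\label{lem:wick}
Let $F_1,\dots,F_r$ have a single branch. The vector $(T_{F_u}(1,2))_{u\le r}$ is independent of $E_{12}$, and it converges with all moments to a centered Gaussian vector. Its Wick product, taken with respect to the limiting covariance, differs from $T_{F_1\parallel\cdots\parallel F_r}(1,2)$ by $O(n^{-1/2})$ in $L^2$.
\end{lemma}

\begin{proof}
Independence holds because the roots are not adjacent. Expand $\prod_uT_{F_u}(1,2)$. Including the normalization, an index shared by $m$ vertices contributes $n^{1-m/2}$ if it is free and $n^{(1-m)/2}$ otherwise. A free index has $m\ge2$. Hence a term is $O(n^{-1/2})$ unless every summed index is either unshared, or free with $m=2$.

Consider such a term, and a free index shared by $F_u$ and $F_{u'}$. All of its edges belong to both networks. Its non-root neighbors are therefore shared by $F_u$ and $F_{u'}$, and so are free as well. Since both networks have a single branch, the two placements coincide entirely. The sum over these coincidences contributes
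\[
 C_{uu'}=\lim\E[T_{F_u}(1,2)T_{F_{u'}}(1,2)]
\]
up to $O(1/n)$. The networks that are not paired in this way are placed disjointly. Thus
\[
 \prod_uT_{F_u}(1,2)=\sum_\pi\Big(\prod_{\{u,u'\}\in\pi}C_{uu'}\Big)T_{F_\pi}(1,2)+O(n^{-1/2}).
\]
Here $\pi$ ranges over partial matchings of $[r]$, and $F_\pi$ is the parallel composition of the unmatched networks. We set $T_{F_\pi}=1$ if $\pi$ is perfect.

Taking expectations leaves only the perfect matchings, which gives the Gaussian moments. Wick products are defined by the same triangular system of identities without the error term. The last assertion follows by induction on $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entry}]
By Lemma~\ref{lem:wick}, the covariance of $(\widetilde S_{12},\widetilde M_{12})$ converges for every approximation $\widetilde M$ of $M$. Hence the covariance of $(S_{12},M_{12})$ converges. After replacing $\widetilde M$ by a nearby linear combination of $\widetilde M$ and $\widetilde S$, we may assume that the two limits are equal. Then $(\widetilde S_{12},\widetilde M_{12})$ is independent of $E_{12}$ and converges with all moments to $(\ms,\mm)$. Letting the approximation error tend to zero gives $(S_{12},M_{12},E_{12})\Rightarrow(\ms,\mm,\me)$.

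The density of $S_{12}$ converges to $\phi$ in $L^1$. For a continuous $k':\R\to[0,1]$, it follows that
\[
 \Prob\big[A_{12}\ne\1\{U_{12}\le k'(S_{12})\}\big]\to\E|k(\ms)-k'(\ms)| .
\]
The right side can be made arbitrarily small. We may therefore include $A_{12}$ in the joint convergence, with either $M$ or $\widetilde M$.

The variable $\mathsf w$ is a square-integrable function of $(\ms,\mm,\me)$ that is orthogonal to $1,\ms,\mm$. It is therefore within $\eps$ in $L^2$ of a finite sum $\Pi(\ms,\mm,\me)$ of terms of two kinds:
\begin{itemize}
\item a Wick monomial in $(\ms,\mm)$ of degree at least two;
\item a Wick monomial of any degree, times a bounded continuous centered function of $\me$.
\end{itemize}
Evaluate $\Pi$ at $(\widetilde S_{ij},\widetilde M_{ij},E_{ij})$. By Lemma~\ref{lem:wick}, up to $O(n^{-1/2})$ the result is a combination of networks that have at least two parallel branches or an edge between the roots. All such networks are inseparable.

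Since $f$ is Lipschitz, replacing $M$ by $\widetilde M$ changes $W$ by $O(\|M-\widetilde M\|)$. After this replacement, joint convergence and bounded moments give
\[
 \E\big[(W_{12}-\Pi(\widetilde S_{12},\widetilde M_{12},E_{12}))^2\big]\to\E[(\mathsf w-\Pi)^2]\le\eps^2 .
\]
Thus $W$ is of noise type. The same argument with $\Pi=0$ gives its limiting variance.
\end{proof}

\subsection{Matrix products}

The \emph{series composition} $F_1\cdots F_\ell$ identifies the second root of each network with the first root of the next. We call the identified vertices \emph{junctions}. For $\ell\ge2$, the result has a single branch.

Fix a symmetric finite combination $\widetilde W$ of inseparable networks, with $\E[\widetilde W_{12}^2]\to\Delta$. For a word $\omega$ in the letters $s$ and $w$, define $T_\omega$ by series composition. Each letter $w$ stands for the combination defining $\widetilde W$, and we extend multilinearly. Thus $T_s=\widetilde S$ and $T_w=\widetilde W$. Set $T_\varnothing=\sqrt n\,\mathrm{Id}$, and let $\omega^-$ be $\omega$ with its first letter deleted.

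\begin{lemma}[Free Wick rule]\label{lem:freewick}
For every word $\omega$,
\begin{align*}
 n^{-1/2}\,\widetilde WT_\omega&=T_{w\omega}+\Delta\1\{\omega_1=w\}T_{\omega^-}+B,\\
 n^{-1/2}\,\widetilde ST_\omega&=T_{s\omega}+\1\{\omega_1=s\}\big(\sqrt{n/d}\,T_\omega+T_{\omega^-}\big)+B',
\end{align*}
where $\|B\|_F/n$ and $\|B'\|_F/n$ are $O(n^{-1/2})$ in $L^4$.
\end{lemma}

\begin{proof}
The identities are exact for the empty word. Otherwise, let each of $F,F_1,\dots,F_\ell$ be either $s$ or inseparable, and put $F'=F_1\cdots F_\ell$. We expand
\[
 n^{-1/2}\sum_jT_F(i,j)T_{F'}(j,l).
\]
For one term of the expansion, let $V_{\mathrm{sh}}$ be the set of indices used by both placements, and let $V_{\mathrm{fr}}$ be the set of free indices. Then $j\in V_{\mathrm{sh}}$ and $V_{\mathrm{fr}}\subseteq V_{\mathrm{sh}}\setminus\{i,l\}$. Put $m=|V_{\mathrm{sh}}\setminus V_{\mathrm{fr}}|$.

\medskip\noindent\textbf{Step I: the size of a term.}
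Let $v$ be the total number of non-root vertices of $F$ and $F'$. The normalization is of order $n^{-(v+1)/2}$. If $i\ne l$, there are $v+2-|V_{\mathrm{sh}}|$ summed indices, so the term is $O(n^{(1-m)/2})$ in every $L^q$. If $i=l$, there is one more summed index, but there are only $n$ diagonal entries. In both cases the contribution to $\|\cdot\|_F/n$ is $O(n^{(1-m)/2})$.

Every edge at a free index belongs to both placements, so every neighbor of a free index is shared. Follow a path in $F$ from $j$ to $i$. Its first index outside $V_{\mathrm{fr}}$ is shared, so $m\ge1$. It remains to list the terms with $V_{\mathrm{sh}}\setminus V_{\mathrm{fr}}=\{x\}$.

\medskip\noindent\textbf{Step II: the leading terms.}
Every vertex of a network lies on a simple path between the roots. Hence each component of $F-x$ contains a root of $F$. A component that meets $V_{\mathrm{fr}}$ lies inside $V_{\mathrm{fr}}$, so its root must be $j$. The same holds in $F'$.

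If $x=j$, it follows that $V_{\mathrm{fr}}$ is empty. The placements then share only $j$, and these terms sum to $T_{FF'}(i,l)$.

If $x\ne j$, then $j$ is free, and $V_{\mathrm{fr}}$ is the component of $j$ both in $F-x$ and in $F'-x$. Thus $x$ either equals $i$ or separates the roots of $F$. Likewise, $x$ either equals $l$ or separates the roots of $F'$. The parts of $F$ and $F'$ between $j$ and $x$ coincide, and all their edges are replaced by means. The separating vertices of $F'$ are its junctions and the coordinate vertices of those $F_u$ that equal $s$. There are two cases.

\begin{itemize}
\item \emph{The index $x$ equals $i$.} The common part is all of $F$. Since $x$ is a sample index, this part also equals $F_1\cdots F_u$ for some $u$. The network $F$ has no separating sample vertex, so $u=1$. Summing over the free indices cancels the normalization of $F$ and $F_1$, up to a factor $1+O(1/n)$. These terms give
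\[
 \Big(\lim\E[T_F(1,2)T_{F_1}(2,1)]\Big)\,T_{F_2\cdots F_\ell}(i,l).
\]
For $\ell=1$ we have $i=l$, and the last factor is $\sqrt n=T_\varnothing(i,i)$. The coefficient is one if $F=F_1=s$. It is zero if exactly one of $F,F_1$ equals $s$.

\item \emph{The index $x$ separates the roots of $F$.} Then $F=s$, and $x$ is its coordinate index. The common part is the edge $jx$, so $F_1=s$. Removing this edge leaves a placement of $F'$ with roots $i,l$. The sum over $j$ gives the coefficient $(n-O(1))/\sqrt{nd}$. These terms give $\sqrt{n/d}\,T_{F'}(i,l)$, up to a factor $1+O(1/n)$.
\end{itemize}

Summing over the networks in $\widetilde W$ turns the coefficient in the first case into $\lim\E[\widetilde W_{12}\widetilde W_{21}]=\Delta$. This proves both identities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
Approximate $W$ by $\widetilde W$, rescaled so that its limiting variance is exactly $\Delta$. Put $\widetilde R=(\widetilde S+\widetilde W)/\sqrt n$. A Lipschitz function of a symmetric matrix is Lipschitz in the Frobenius norm, with the same constant. It therefore suffices to study $\eta(\widetilde R)$.

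Consider the full Fock space whose orthogonal basis consists of the words in $s$ and $w$. Give the letters squared norms $1$ and $\Delta$. With $L_s,L_w$ the operators that prepend a letter, define
\[
 \mathbf w=L_w+L_w^*,\qquad
 \mathbf s=L_s+L_s^*+\sqrt\beta\,L_sL_s^*,\qquad
 \mathbf r=\mathbf s+\mathbf w .
\]
In the vacuum state $\tr$, the variables $\mathbf s$ and $\mathbf w$ are free. The first has law $\mu_\beta$, and the second is semicircular with variance $\Delta$~\cite[Lectures~7 and~13]{NS06}. Thus $\mathbf r$ has density $\varrho_\Delta$.

Lemma~\ref{lem:freewick} says that multiplication by $\widetilde R$ acts on the matrices $T_\omega$ as $\mathbf r$ acts on words. We iterate this statement. Each error is multiplied by a fixed power of $\widetilde R$, whose operator norm is $O(n^{1/4})$ in $L^4$ by Lemma~\ref{lem:moments}(b). Hence, for every polynomial $\Pi$,
\begin{equation}\label{eq:fock}
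 \Big\|\sqrt n\,\Pi(\widetilde R)-\sum_\omega c_\omega T_\omega\Big\|\to0,
 \qquad\text{where }\ \Pi(\mathbf r)\varnothing=\sum_\omega c_\omega\,\omega .
\end{equation}
For a semicircular variable free from $\mathbf s$, integration by parts gives
\[
 \tr(\mathbf w\,\Pi(\mathbf r))=\Delta\iint\frac{\Pi(x)-\Pi(y)}{x-y}\,\varrho_\Delta(x)\varrho_\Delta(y)\,dx\,dy .
\]
Together with~\eqref{eq:conjugate}, this identifies the coefficients of the words of length at most one:
\[
 c_\varnothing=\int\Pi\varrho_\Delta,\qquad
 c_w=\int\Pi\,\xi_\Delta\varrho_\Delta,\qquad
 c_s=\int x\,\Pi\varrho_\Delta-\Delta c_w .
\]

Only $T_\varnothing$ has a nonzero diagonal. Taking traces in~\eqref{eq:fock} shows that the expected spectral law of $\widetilde R$ converges to $\varrho_\Delta$ with all moments. In particular,
\[
 \big\|\sqrt n\,(\eta-\Pi)(\widetilde R)\big\|^2\to\int(\eta-\Pi)^2\varrho_\Delta .
\]
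Choose $\Pi$ to make this small. Then $c_w$ is small, because $\eta$ is orthogonal to $\xi_\Delta$. Every word other than $\varnothing$ and $w$ gives a combination of single-branch networks. Hence $M$ is of Gaussian type.

By~\eqref{eq:fock}, the off-diagonal part of $\sqrt n\,\Pi(\widetilde R)$ has limiting squared norm $\int\Pi^2\varrho_\Delta-c_\varnothing^2$. Its limiting covariance with $\widetilde S$ is $c_s$, since no other word contains a network isomorphic to $s$. Letting $\Pi\to\eta$ gives the two stated moments.
\end{proof}

\section{Matching information bounds}\label{sec:area}

In this section $(k,\beta)$ is regular. Define
\[
 I_n(\lambda)=N^{-1}I\big(S;\,A,\sqrt\lambda S+Z\big).
\]
The edges are independent given $S$, and each has marginal probability $p_d\to p$. Hence
\begin{equation}\label{eq:entropy}
 \frac{\KL(P\Vert Q)}N=h(p_d)-\frac{\Ent(A)}N=\iota(1)-I_n(0)+o(1).
\end{equation}
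We will determine the limit of $I_n(0)$.

\subsection{The potential}

Let
\[
 \Psi_{t,\lambda}(a)=\delta(a)+\frac12\log\Big(1+\frac\lambda{b(a)}\Big)+t\,\iota(b(a)+\lambda),
 \qquad\psi(t,\lambda)=\inf_{a\ge0}\Psi_{t,\lambda}(a).
\]

\begin{lemma}[Derivatives of the potential]\label{lem:potential}
The infimum is attained at $a_{t,\lambda}$. Moreover, $\psi(0,0)=0$ and
\[
 \partial_t\psi=\iota(b_{t,\lambda}+\lambda),\qquad
 \partial_\lambda\psi=\tfrac12v_{t,\lambda}(b_{t,\lambda}),\qquad
 \psi(1,\Lambda)\le\Sigma(\Lambda)+\tfrac14+\iota(1+\Lambda).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:rescale}, with $b=b(a)$,
\[
 \Psi_{t,\lambda}(a)=\Sigma(a)+\frac14-\frac12\log(a+b)+\frac12\log(b+\lambda)+t\,\iota(b+\lambda).
\]
As a function of two variables $(a,b)$, the right side is continuously differentiable. By Lemma~\ref{lem:free}(c), its derivative in $a$ vanishes on the curve $b=b(a)$. By Lemma~\ref{lem:scalar}, its derivative in $b$ on this curve is $D_{t,\lambda}(a)/(2b)$. Since $b(a)$ is continuous and nondecreasing, we obtain the Stieltjes identity
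\[
 d\Psi_{t,\lambda}(a)=\frac{D_{t,\lambda}(a)}{2b(a)}\,db(a).
\]
The function $D_{t,\lambda}$ is negative before $a_{t,\lambda}$ and positive after it. Thus $a_{t,\lambda}$ is a minimizer.

This minimizer is continuous in $(t,\lambda)$. The partial derivatives of $\psi$ are therefore those of $\Psi$ at the minimizer, as stated. Also $a_{0,0}=0$ and $\Psi_{0,0}(0)=0$. For the last inequality, evaluate $\Psi_{1,\Lambda}$ at $a=\Lambda$.
\end{proof}

In particular, the constant in~\eqref{eq:K} satisfies
\begin{equation}\label{eq:Kpsi}
 \cK=\iota(1)-\psi(1,0)=\int_0^1\cI(b_{t,0})\,dt .
\end{equation}

\subsection{The upper bound}

\begin{proposition}[Prediction in layers]\label{prop:code}
For every $\eps>0$ there is a probability mass function $\widehat P$ on graphs, depending on auxiliary randomness independent of $A$, such that
\[
 \limsup N^{-1}\E[-\log\widehat P(A)]\le h(p)-\cK+\eps .
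\]
It can be evaluated with a bounded number of entrywise and spectral maps. Consequently, $\limsup I_n(0)\le\psi(1,0)$.
\end{proposition}

\begin{proof}
Fix an integer $L$, and put the pair $\{i,j\}$ in layer $\ell\in\{0,\dots,L-1\}$ if $\ell/L\le U'_{ij}<(\ell+1)/L$. For layer $\ell$, run the algorithm with $t=\ell/L$ and $\lambda=0$. It reads $A$ only on the earlier layers. By Proposition~\ref{prop:iteration}, it produces a matrix $M^{(\ell)}$ whose precision $b$ satisfies $\cI(b)\ge\cI(b_{\ell/L,0})-\eps/3$.

Choose a continuous function $\pi_\ell$, bounded away from zero and one, such that $\pi_\ell(\mm_b)$ predicts $\my$ with expected logarithmic loss at most $h(p)-\cI(b)+\eps/3$. Define $\widehat P$ by drawing the layers in order, with a pair in layer $\ell$ present independently with probability $\pi_\ell(M^{(\ell)}_{ij})$.

By Proposition~\ref{prop:entry}, the limit of $(M^{(\ell)}_{12},A_{12})$ is independent of $U'_{12}$. Conditioning on the layer of the pair therefore does not change this limit. Hence
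\[
 \limsup N^{-1}\E[-\log\widehat P(A)]
 \le h(p)-\frac1L\sum_{\ell=0}^{L-1}\cI(b_{\ell/L,0})+\frac{2\eps}3 .
\]
For large $L$, the Riemann sum is within $\eps/3$ of $\cK$ by~\eqref{eq:Kpsi}. Finally, $\Ent(A)\le\E[-\log\widehat P(A)]$. The last assertion follows from~\eqref{eq:entropy} and~\eqref{eq:Kpsi}.
\end{proof}

\subsection{The lower bound}

We need one estimate for the model without the graph. It is one half of the known formula for Gaussian matrix denoising~\cite{MKMZ22,PBM24}. Appendix~\ref{app:gaussian} gives a direct proof.

\begin{lemma}[Gaussian observations]\label{lem:gaussian}
For every $\Lambda>0$,
\[
 \liminf N^{-1}I(S;\sqrt\Lambda S+Z)\ge\Sigma(\Lambda)+\tfrac14 .
\]
\end{lemma}

\begin{proposition}[The converse]\label{prop:converse}
For every $\lambda\ge0$, we have $\liminf I_n(\lambda)\ge\psi(1,\lambda)$.
\end{proposition}

\begin{proof}
Let $m_n(u)$ be the Bayes risk for $S_{12}$ given $A$ and $\sqrt uS+Z$. Then $m_n\le1$, and $I_n'(u)=m_n(u)/2$ by~\cite{GSV05}. By~\eqref{eq:estimator} and Lemma~\ref{lem:potential},
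\[
 \limsup m_n(u)\le v_{1,u}(b_{1,u})=2\,\partial_u\psi(1,u).
\]
Fix $\Lambda>\lambda$. The reverse Fatou lemma gives
\[
 \limsup\big(I_n(\Lambda)-I_n(\lambda)\big)\le\psi(1,\Lambda)-\psi(1,\lambda).
\]
Discarding the graph and using Lemma~\ref{lem:gaussian}, we have $\liminf I_n(\Lambda)\ge\Sigma(\Lambda)+1/4$. By Lemma~\ref{lem:potential}, the right side is at least $\psi(1,\Lambda)-\iota(1+\Lambda)$. Therefore
\[
 \liminf I_n(\lambda)\ge\psi(1,\lambda)-\iota(1+\Lambda).
\]
Let $\Lambda\to\infty$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:code} and~\ref{prop:converse} give $I_n(0)\to\psi(1,0)$. The limits of the divergence and the entropy follow from~\eqref{eq:entropy} and~\eqref{eq:Kpsi}.

Since $v_{1,0}=v$, estimate~\eqref{eq:estimator} gives $\limsup\mmse_n\le v(b_{1,0})$. For the reverse inequality, recall that $m_n$ is nonincreasing. For every $\lambda>0$,
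\[
 \liminf\mmse_n\ge\liminf\frac{2(I_n(\lambda)-I_n(0))}\lambda
 \ge\frac{2(\psi(1,\lambda)-\psi(1,0))}\lambda .
\]
As $\lambda\downarrow0$, the right side tends to $v(b_{1,0})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
We first show that the log likelihood ratio concentrates. The graph is a function of the independent blocks $(X_i,(U_{ij})_{j<i})$. Let $A^{-i}$ be the graph with vertex $i$ deleted, which does not depend on block $i$. Given $A^{-i}$, the graph takes at most $2^{n-1}$ values. Hence $-\log P(A\mid A^{-i})$ exceeds $n\log2+u$ with probability at most $e^{-u}$. The Efron--Stein inequality gives
\[
 \Var(\log P(A))\le\sum_i\E\big[(\log P(A\mid A^{-i}))^2\big]=O(n^3).
\]
Distinct edges are uncorrelated under $P$, so $\log Q(A)$ has variance $O(n^2)$. Thus
\begin{equation}\label{eq:aep}
 N^{-1}\log\frac{P(A)}{Q(A)}\to\cK\quad\text{in probability under }P .
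\end{equation}

For (a), fix $\eps'>0$ and intersect the rejection region with $\{P(A)\le e^{N(\cK+\eps')}Q(A)\}$. By~\eqref{eq:aep}, the intersection has $P$-probability at least $1-\eps-o(1)$. Its $Q$-probability is therefore at least $(1-\eps-o(1))e^{-N(\cK+\eps')}$.

For (b), the estimator is given by~\eqref{eq:estimator}. For the test, take $\widehat P$ from Proposition~\ref{prop:code} with accuracy $\eps^2/4$. Reject $Q$ when
\[
 \widehat P(A)\ge e^{N(\cK-\eps)}Q(A).
\]
Markov's inequality under $Q$ gives the stated type I error. Under $P$, the variable $\log(P(A)/\widehat P(A))$ has mean at most $N(\eps^2/4+o(1))$, by Theorem~\ref{thm:main}. Its negative part has mean at most one. It therefore exceeds $\eps N/2$ with probability at most $\eps/2+o(1)$. Together with~\eqref{eq:aep}, this gives the stated power.
\end{proof}

\section{Regular kernels and limiting cases}\label{sec:regular}

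Let $k^{(b)}(m)=\E[k(m+\ms/\sqrt b)]$. Gaussian integration by parts shows that the covariance of $\ms$ and $\my$ given $\mm_b$ is $(k^{(b)})'(\mm_b)/b$. Since $\my$ is binary,
\begin{equation}\label{eq:J}
 J(b)=\frac1b\,\E\bigg[\frac{(k^{(b)})'(\mm_b)^2}{k^{(b)}(\mm_b)(1-k^{(b)}(\mm_b))}\bigg].
\end{equation}
In particular, $J(1)=\gamma^2$.

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
\textbf{Part (a).}
If $J$ is nonincreasing, then $b\,v_{t,\lambda}(b)$ is a product of two nonnegative nondecreasing functions of $b$. By Lemma~\ref{lem:free}(a) and (b), $D_{t,\lambda}$ is strictly increasing. It therefore has a unique zero.

Suppose that $k$ and $1-k$ are log-concave. Given $(\mm_b,\my)$, the law of $\ms$ is a Gaussian of variance $1/b$ reweighted by a log-concave function. Its variance $V$ is at most $1/b$~\cite{BL76}. Lemma~\ref{lem:scalar} gives $J'(b)=-\E[V-bV^2]\le0$.

Now let $k=c_0+c_1\1\{s>0\}$. If $c_1=0$, then $J=0$. Otherwise, we may assume by reflection that $c_1>0$. Put $c=c_0/c_1$ and $c'=(1-c_0-c_1)/c_1$. With $z=\sqrt b\,\mm_b\sim N(0,b-1)$, formula~\eqref{eq:J} becomes
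\[
 J(b)=c_1\E\bigg[\frac{\phi(z)^2}{c+\mathsf N(z)}+\frac{\phi(z)^2}{c'+\mathsf N(-z)}\bigg].
\]
The law of $z$ is symmetric. It therefore suffices to show that, for every $c\ge0$,
\[
 \frac{\phi(z)^2}{c+\mathsf N(z)}+\frac{\phi(z)^2}{c+\mathsf N(-z)}
 =(2c+1)\bigg(\frac{c^2+c}{\phi(z)^2}+\frac{\mathsf N(z)\mathsf N(-z)}{\phi(z)^2}\bigg)^{-1}
\]
is nonincreasing in $|z|$. The ratio $\mathsf N(-z)/\phi(z)=\int_0^\infty e^{-zu-u^2/2}\,du$ is log-convex. Hence $\mathsf N(z)\mathsf N(-z)/\phi(z)^2$ is even and log-convex, and so is nondecreasing in $|z|$. The same is true of $1/\phi(z)^2$.

\medskip\noindent\textbf{Part (b).}
By~\eqref{eq:rescale}, equation~\eqref{eq:fixed} is equivalent to $a=\alpha(b(a))$, where $\alpha(b)=1/v_{t,\lambda}(b)-b$. Lemma~\ref{lem:scalar} gives
\[
 v_{t,\lambda}(b)\ge\frac1{4(b+\lambda)},\qquad
 -\frac3{(b+\lambda)^2}\le v_{t,\lambda}'(b)\le0 .
\]
Thus $|\alpha'|\le48$ for every $k$, $t$ and $\lambda$. By Lemma~\ref{lem:free}(d), there is an absolute constant $C$ such that $|b'(a)|\le C\beta$ for all $a$ when $\beta$ is small. For $\beta\le\beta_0$, the map $a\mapsto\alpha(b(a))$ is therefore a contraction.
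\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limits}]
\textbf{Part (a).}
Lemma~\ref{lem:free}(d) gives $b(a)=1+\beta\theta^2+o(\beta)$ uniformly in $a$. At $\lambda=0$, equation~\eqref{eq:fixed} reads $a/(a+b)=tJ(b)$. Hence its solution has $\theta=t\gamma^2+o(1)$, uniformly in $t$. Since $\cI(1)=0$ and $\cI'(b)=J(b)/(2b)$, we obtain $\cI(b_{t,0})=\frac12\beta t^2\gamma^6+o(\beta)$. Now integrate over $t$.

\medskip\noindent\textbf{Part (b).}
We first show that, as $\beta\to\infty$,
\begin{equation}\label{eq:lowrank}
 1-\varphi(a)\le\frac2\beta\quad(a\ge0),\qquad
 1-\varphi(a)\ge\frac{2-o(1)}\beta\quad(a\ge1).
\end{equation}
For $\beta>1$, the law $\mu_\beta$ has an atom of mass $m=1-1/\beta$ at $-\beta^{-1/2}$. Its remaining mass lies in $[\sqrt\beta-2,\sqrt\beta+2]$.

Translate the atom to zero and let $a\to\infty$. By the subordination equation~\eqref{eq:subordination}, the Cauchy transform of $\rho_a$ converges to the solution of $g=m/(z-g)$. Thus $\rho_a$ converges vaguely to $m$ times the semicircle density of variance $m$. Lower semicontinuity of $\int\rho^3$ gives $\lim_{a\to\infty}\varphi(a)\ge m^2$. The first bound follows because $\varphi$ is decreasing.

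For the second bound it suffices to take $a=\Delta=1$. By~\eqref{eq:conjugate} with $f=\xi_1$,
\[
 1-\varphi(1)=\iint\Big(1-\frac{\xi_1(x)-\xi_1(y)}{x-y}\Big)\varrho_1(x)\varrho_1(y)\,dx\,dy .
\]
The set $\{\varrho_1>0\}$ is a finite union of intervals, since the Cauchy transform is algebraic. On this set $\xi_1'<1$ by~\eqref{eq:slope}, and off the support $\xi_1'<0$. Hence the integrand is nonnegative. By Weyl's inequality for eigenvalues, $\varrho_1$ has mass $m$ in $[-3,2]$ and mass $1/\beta$ in $[\sqrt\beta-4,\sqrt\beta+4]$. Also $|\xi_1|\le2$. Pairs with one point in each interval thus contribute $(2-o(1))/\beta$. This proves~\eqref{eq:lowrank}.

For the hard kernel, \eqref{eq:J} shows that $J>0$ and $\sqrt b\,J(b)\to c_p$ as $b\to\infty$. Write $a=a_{1,0}$ and $b=b_{1,0}$. Then $J(b)=1-\varphi(a)\le2/\beta$, so $b\to\infty$. Hence $a=bJ(b)/(1-J(b))\to\infty$, and~\eqref{eq:lowrank} gives $J(b)\sim2/\beta$. Therefore $b\sim(c_p\beta/2)^2$, and $v(b)\sim1/b$ has the stated form.
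\end{proof}

\section{Discussions}\label{sec:discussion}

\noindent\textbf{The optimal statistic.}
Near the detection threshold, the kernels of~\cite{HL26} enter the answer through two traces. In proportional dimension the kernel enters through the function $J$, and an optimal test is obtained by alternating entrywise and spectral maps. Corollary~\ref{cor:limits}(a) shows that the signed triangle signal is the leading term of the resulting formula when $d/n$ is large.

\medskip\noindent\textbf{Kernels that are not regular.}
We do not prove~\eqref{eq:K} for every profile at every ratio. For example, a nonconstant even profile has $J(1)=0$, so $a=0$ solves~\eqref{eq:fixed} at $\lambda=0$. By~\eqref{eq:lowrank}, another solution appears when $\beta$ is large. Our algorithm is only guaranteed to reach the smallest solution, and the two bounds of Section~\ref{sec:area} need not meet. We conjecture that~\eqref{eq:K} remains the limit of $\KL(P\Vert Q)/N$ in this case, and that efficient algorithms do not always attain it.

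\medskip\noindent\textbf{Sparse graphs and other channels.}
Our results assume that the density converges to a limit in $(0,1)$. Sparse graphs would need estimates that are uniform in the profile. Lemmas~\ref{lem:wick} and~\ref{lem:freewick} do not use the fact that the observations are binary. They should therefore be useful for other entrywise problems at extensive rank, such as matrix completion.

\appendix

\section{Estimates for free convolution}\label{app:free}

We use the following facts from~\cite{Bia97}. The Cauchy transform $g_\Delta$ of $\varrho_\Delta$ extends to the real line, where it equals $\xi_\Delta/2-i\pi\varrho_\Delta$. It satisfies $|g_\Delta|\le\Delta^{-1/2}$. It is H\"older continuous, locally uniformly in $\Delta$, and hence jointly continuous in $(x,\Delta)$. It solves
\begin{equation}\label{eq:subordination}
 g_\Delta(z)=\int\frac{d\mu_\beta(y)}{\omega-y},\qquad\omega=z-\Delta g_\Delta(z).
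\end{equation}
We also use two results of Voiculescu~\cite{Voi93}; see also~\cite[Chapter~8]{MS17}. The free Stam inequality and the free de Bruijn identity state that
\begin{equation}\label{eq:voiculescu}
 \frac1{\Phi_{\Delta+u}}\ge\frac1{\Phi_\Delta}+u\quad(u\ge0),\qquad
 \frac d{d\Delta}\iint\log|x-y|\,\varrho_\Delta(x)\varrho_\Delta(y)\,dx\,dy=\frac{\Phi_\Delta}2 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
\textbf{Step I: strict monotonicity of $\varphi$.}
Let $x$ be real with $\varrho_\Delta(x)>0$. The imaginary part of~\eqref{eq:subordination} gives $\Delta\int|\omega-y|^{-2}d\mu_\beta(y)=1$. Since $\mu_\beta$ is not a point mass, it follows that
\[
 \zeta:=\Delta\int\frac{d\mu_\beta(y)}{(\omega-y)^2}\quad\text{satisfies}\quad|\zeta|<1 .
\]
By the implicit function theorem, $g_\Delta(x)$ is smooth in $(x,\Delta)$ on the set $\{\varrho_\Delta(x)>0\}$. There it satisfies $\partial_x\omega=1/(1-\zeta)$ and $\partial_\Delta g+g\,\partial_xg=0$. The real part of $1/(1-\zeta)$ exceeds $1/2$. Taking the real part of the first equation and the imaginary part of the second gives
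\begin{equation}\label{eq:slope}
 \Delta\,\partial_x\xi<1,\qquad
 \partial_\Delta\varrho+\tfrac12\partial_x(\xi\varrho)=0 .
\end{equation}
The first inequality also appears as a bound on the density of a Brown measure in~\cite{HZ23}.

Let $f(u)=(u-\eps)_+^3$. Then $f(\varrho)$ is supported in a compact part of $\{\varrho>0\}$. By~\eqref{eq:slope} and integration by parts,
\[
 \frac d{d\Delta}\Big(\Delta\int f(\varrho)\Big)
 =-\frac{3\eps}2\int(\varrho-\eps)_+^2
 +\frac12\int\big(\varrho f'(\varrho)-f(\varrho)\big)(1-\Delta\,\partial_x\xi).
\]
The first term is $O(\eps)$, locally uniformly in $\Delta$. The second integrand is nonnegative, and it converges to the positive function $2\varrho^3(1-\Delta\,\partial_x\xi)$ as $\eps\to0$. Integrate over an interval of $\Delta$ and apply Fatou's lemma. This shows that $\Delta\Phi_\Delta$ is strictly increasing. By~\eqref{eq:rescale}, $\varphi$ is strictly decreasing on $(0,\infty)$. It is continuous there by the joint continuity of $\varrho$.

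\medskip\noindent\textbf{Step II: laws close to the semicircle.}
Rescale $\rho_a$ to have variance one. The new law has $R$-transform $(1-\theta)g+\theta g/(1-\kappa g)$, where $\kappa=\sqrt{\beta\theta}$. Its free Fisher information is $\Upsilon=(1+a)\varphi(a)$. We treat $\theta$ and $\kappa$ as independent parameters, with $|\kappa|$ small.

At a point $x$ where the density is positive, the Cauchy transform $g$ satisfies
\[
 x=\frac1g+(1-\theta)g+\frac{\theta g}{1-\kappa g},\qquad
 \frac1{|g|^2}=1-\theta+\frac\theta{|1-\kappa g|^2}.
\]
The second equation is the imaginary part of the first. For $|\kappa|<1/2$ it has no solution with $|g|\ge2$. For small $|\kappa|$, its solutions in the lower half-plane therefore form a single arc $g=re^{-i\vartheta}$, $0<\vartheta<\pi$. The radius $r$ is smooth in $(\vartheta,\theta,\kappa)\in[0,\pi]\times[0,1]\times[-\kappa_0,\kappa_0]$.

The map $x\mapsto g$ is continuous, and the first equation shows that it is injective where the density is positive. At the ends of each interval of positivity, $g$ is real. Hence there is exactly one such interval, and $g$ traverses the whole arc. Thus
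\[
 \Upsilon=-\frac4{3\pi}\int_0^\pi(r\sin\vartheta)^3\,\partial_\vartheta x\,d\vartheta
\]
is smooth in $(\theta,\kappa)$. It is even in $\kappa$, by reflection of the law. It equals one when $\theta=0$ or $\kappa=0$. Therefore $1-1/\Upsilon=\theta\kappa^2\,\Xi(\theta,\kappa)$ for a smooth function $\Xi$. Since $1-1/b(a)=(1-1/\Upsilon)/\theta$, this is the formula in (d).

To find $\Xi(\theta,0)$, expand the two equations. Up to $O(\kappa^2)$,
\[
 r=1-\theta\kappa\cos\vartheta,\qquad
 x=2\cos\vartheta+\theta\kappa\cos2\vartheta,\qquad
 2\operatorname{Re}g-x=-\theta\kappa(x^2-1).
\]
For a law of variance one, $\Upsilon-1$ is the mean square of $2\operatorname{Re}g-x$, by~\eqref{eq:conjugate}. Under the semicircle law, $x^2-1$ has mean square one. Hence $\Upsilon=1+\theta^2\kappa^2+O(\kappa^3)$, and $\Xi(\theta,0)=\theta$.

\medskip\noindent\textbf{Step III: the remaining assertions.}
Step II shows that $\varphi(a)\to1$ and $b(a)\to1$ as $a\to0$. With Step I, this proves (a) and the continuity of $b$. The monotonicity of $b$ follows from~\eqref{eq:rescale} and the first part of~\eqref{eq:voiculescu}.

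The second part of~\eqref{eq:voiculescu}, after rescaling, gives
\[
 \Sigma'(a)=\frac{1-\varphi(a)}{2a}=\frac1{2(a+b(a))}.
\]
As $a\to0$, the densities $\rho_a$ are bounded by $1/\pi$, have uniformly bounded supports, and converge weakly to the semicircle law. Hence $\Sigma(a)\to\Sigma(0)=-1/4$. This proves (c).
\end{proof}

\section{The Gaussian model}\label{app:gaussian}

The proof combines the volume calculation behind free entropy~\cite{BG97} with the regularity of Gaussian mixture densities~\cite{PW16}.

\begin{proof}[Proof of Lemma~\ref{lem:gaussian}]
Let $S^\circ=(GG^\top-d\,\mathrm{Id})/\sqrt d$. Let $Z^\circ$ be an independent symmetric Gaussian matrix with density proportional to $\exp(-\|Z^\circ\|_F^2/4)$, so that its off-diagonal entries have variance one. Fix $a>0$ and set $B=\sqrt a\,S^\circ+Z^\circ$. Its density $f$, with respect to Lebesgue measure on the entries $B_{ij}$ with $i\le j$, is invariant under orthogonal conjugation. Also $f\le1$.

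\medskip\noindent\textbf{Step I: a volume bound.}
Let $x_i$ be the $(i-\frac12)/n$ quantile of $\rho_a$. Fix $0<\eps<1/2$. Let $\mathcal O$ be the set of symmetric matrices whose ordered eigenvalues $\sqrt n\,y_i$ satisfy $\sum_i(y_i-x_i)^2\le\eps^2n$. By asymptotic freeness~\cite[Section~5.4]{AGZ10} and convergence of the second moment, $\Prob[B\in\mathcal O]\to1$.

By the Weyl integration formula, Lebesgue measure induces the density $C_n\prod_{i<j}|y_i-y_j|$ on the normalized eigenvalues. Mehta's integral~\cite[Section~2.5]{AGZ10} and Stirling's formula give
\[
 \log\int e^{-n\sum_iy_i^2/4}\prod_{i<j}|y_i-y_j|\,dy=-\tfrac34N+o(n^2).
\]
Comparing with the normalization of $Z^\circ$ yields $\log C_n=N(\frac12\log2\pi+\frac34)+o(n^2)$.

Restrict the eigenvalues to $y_i\in[x_i,x_i+1/n]$. Since $\rho_a\le1/\pi$, we have $|y_i-y_j|\ge|i-j|/n$ on this box. The logarithms are therefore uniformly integrable, and $\sum_{i<j}\log|y_i-y_j|=N\Sigma(a)+o(n^2)$ uniformly on the box. Hence
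\begin{equation}\label{eq:volume}
 \log\operatorname{Vol}(\mathcal O)\ge N\Big(\frac12\log2\pi e+\Sigma(a)+\frac14\Big)-o(n^2).
\end{equation}

\medskip\noindent\textbf{Step II: an entropy bound.}
Suppose that $\|B'-B\|_F\le2\eps n$. Jensen's inequality under the posterior given $B$ shows that
\[
 f(B')\ge f(B)\exp\big(-\eps n\,\E[\|Z^\circ\|_F\mid B]-\eps^2n^2\big).
\]
If $B\in\mathcal O$, every matrix in $\mathcal O$ has an orthogonal conjugate within distance $2\eps n$ of $B$. Since $\int_{\mathcal O}f\le1$, we obtain
\[
 -\log f(B)\ge\log\operatorname{Vol}(\mathcal O)-\eps n\,\E[\|Z^\circ\|_F\mid B]-\eps^2n^2 .
\]
If $B\notin\mathcal O$, we use $-\log f(B)\ge0$. Take expectations, and use~\eqref{eq:volume} and $\E\|Z^\circ\|_F\le n+1$. Then subtract the differential entropy of $Z^\circ$, which is $\frac N2\log2\pi e+O(n)$. Letting $\eps\to0$ gives
\[
 \liminf N^{-1}I(G;B)\ge\Sigma(a)+\tfrac14 .
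\]

\medskip\noindent\textbf{Step III: return to the sphere.}
Let $a<\Lambda$ and put $u=a/\Lambda$. With $Z_1,Z_2$ independent copies of $Z^\circ$, write $B=B_1+B_2$, where
\[
 B_1=\sqrt a\,S+\sqrt u\,Z_1,\qquad
 B_2=\sqrt a\,(S^\circ-S)+\sqrt{1-u}\,Z_2 .
\]
These two matrices are independent given $G$, so $I(G;B)\le I(G;B_1)+I(G;B_2)$. The first term equals $I(S;\sqrt\Lambda S+Z)$, because the diagonal of $B_1$ is pure noise. The second is at most $a\,\E\|S^\circ-S\|_F^2/(4(1-u))=o(n^2)$. Let $a\uparrow\Lambda$ and use the continuity of $\Sigma$.
\end{proof}

\end{document}
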